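\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{theo}{Theorem}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Jt}{JType}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\He}{He}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
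\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[Heisenberg subgroups and Frobenius descent]{Modules of constant Jordan type, Heisenberg subgroups and Frobenius descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq 5$. We solve the realization problem for stable constant Jordan types over every finite group whose Sylow $p$-subgroups contain two non-commuting elements of order $p$, and over the Frobenius kernels of all simple algebraic groups of rank at least two: the types that occur are precisely $a[1]+b[p-1]$. For $p$-solvable groups of order divisible by $p$, the hypothesis is also necessary.

For an elementary abelian $p$-group of rank $r$, we attach sheaves with connection on $\PP^{r-1}$ to modules of constant Jordan type. We deduce that the number of Jordan blocks above a missing block size is divisible by $p^{r-1}$, which is optimal, and we prove the converse of the realization theorem of Benson and Pevtsova.
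\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a finite group scheme over an algebraically closed field $k$ of characteristic $p>0$. Following Carlson, Friedlander and Pevtsova \cite{cfp}, a $kG$-module has constant Jordan type $a_1[1]+\cdots+a_p[p]$ if its pullback along every $\pi$-point has exactly $a_i$ Jordan blocks of size $i$. Omitting the projective blocks $[p]$ gives the stable type. The basic problem of the subject, \cite[Question 9.1]{cfp}, is to decide which types occur for a given $G$.

Most of the work on this problem concerns the elementary abelian group $E_r$ of rank $r\geq 2$, where examples are plentiful. The $W$-modules of Carlson, Friedlander and Suslin \cite{cfs} and their analogs in higher rank, due to Worch \cite{worch}, have blocks of all sizes up to their Loewy length. Worch also finds modules of constant Jordan type in every Auslander-Reiten component of the wild Kronecker algebras. In the opposite direction, Benson \cite{ben10} has shown that the stable type $[i]$ occurs only for $i=1$ and $i=p-1$, and further types with few non-projective blocks are excluded in \cite{bal,ben13}. For restricted Lie algebras, Chang and Farnsteiner have treated the case of one non-projective block \cite[\S 4]{cf22}. They have also observed that conditions such as the equal images property become very restrictive for reductive Lie algebras of large rank \cite{cf17}.

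Our main result is a complete answer to the stable problem for a large class of groups and group schemes. It involves no bound on the number of blocks.

\begin{theo}[A]
Let $p\geq 5$, and let $G$ be
\begin{enumerate}[(i)]
\item a finite group whose Sylow $p$-subgroups contain two non-commuting elements of order $p$, or
\item a finite group scheme whose Lie algebra contains the three-dimensional Heisenberg algebra with trivial $p$-map.
\end{enumerate}
Then the stable types of the $kG$-modules of constant Jordan type are exactly
$$a[1]+b[p-1],\qquad a,b\in\mathbb{N}_0.$$
By contrast, if $G$ is a $p$-solvable group of order divisible by $p$ that does not satisfy (i), then every block size occurs in some $kG$-module of constant Jordan type.
\end{theo}

Thus the only stable types are those of direct sums of Heller shifts of the trivial module. The theorem covers the symmetric groups of degree at least $p^2$, as well as the Chevalley groups in characteristic $p$ and the Frobenius kernels belonging to irreducible root systems of rank at least two. In particular, the stable type of a $W$-module of Loewy length $2\leq d\leq p-2$ never occurs over these groups, nor does any multiple of it. The obstruction comes from a Jacobi identity relating three pencils of $\pi$-points through the centre of a Heisenberg subgroup.

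We then turn to $E_r$ and take the projective blocks into account. A conjecture of Rickard says that $a_j=0$ forces $p$ to divide $a_{j+1}+\cdots+a_p$. The cases $j=1$ and $j=p-1$ are due to Benson \cite{ben14}, see also \cite{book}. We determine the exact modulus, which turns out to grow exponentially with the rank.

\begin{theo}[B]
Let $p$ be any prime and let $M$ be a $kE_r$-module of constant Jordan type $a_1[1]+\cdots+a_p[p]$. If $a_j=0$ for some $1\leq j<p$, then
$$a_{j+1}+\cdots+a_p\equiv 0 \pmod{p^{r-1}}.$$
\end{theo}

No larger modulus is possible, since adding a free module of rank one raises $a_p$ by $p^{r-1}$. The proof rests on connections on the homology sheaves of a Koszul complex over $\PP^{r-1}$.

Connections also shed light on the vector bundles $\cF_1(M)$ of Benson and Pevtsova. Let $F$ be the Frobenius morphism of $\PP^{r-1}$. For odd $p$, these authors realize every bundle $F^*\cE$ as $\cF_1(M)$ with $M$ of stable type $s[1]$, and they show that the Chern numbers $c_1,\ldots,c_{p-2}$ of such a bundle $\cF_1(M)$ are multiples of $p$ \cite[1.1, 1.2]{bp}. We prove that their construction is exhaustive.

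\begin{theo}[C]
Let $p\geq 5$ and $r\geq 2$. A vector bundle of rank $s$ on $\PP^{r-1}$ is isomorphic to $\cF_1(M)$ for a $kE_r$-module $M$ of stable constant Jordan type $s[1]$ if and only if it is the Frobenius pullback of a vector bundle.
\end{theo}

The paper has three sections. In Section 1, we fix notation and study pencils of commuting nilpotent operators. Section 2 contains the proof of Theorem A together with examples. In Section 3, which uses only Lemmas \ref{form} and \ref{tangent} from the earlier sections, we discuss connections on projective space and prove Theorems B and C.

\section{Pencils of constant Jordan type}

We begin with the necessary background from \cite{cfp} and \cite{fp}. All modules are finite dimensional. A \emph{$\pi$-point} of $G$ is a flat algebra homomorphism $K[T]/(T^p)\to KG$, for some field extension $K$ of $k$, that factors through the group algebra of an abelian unipotent subgroup scheme. We identify it with the image of $T$. If all $\pi$-points have the same Jordan type on $M$, we denote this type by $\Jt(M)$. The following facts will be used without further comment (cf. \cite[\S 1]{cfp}, \cite{fp}).

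\begin{enumerate}[(a)]
\item Constant Jordan type is preserved by direct sums and by restriction to subgroup schemes. The Heller shift $\Omega_G^i k$ has stable type $[1]$ for even $i$ and $[p-1]$ for odd $i$.
\item For a finite group, it is enough to test the $\pi$-points of its elementary abelian $p$-subgroups.
\item Let $x_i=g_i-1$ for generators $g_1,\ldots,g_r$ of $E_r$, and let $V\subseteq kE_r$ be the span of the $x_i$. For $E_r$, it is enough to test the non-zero elements of $V$.
\end{enumerate}

The first lemma is well known.

\begin{lemma}\label{form}
Let $S$ be a noetherian local domain with residue field $k$ and fraction field $K$. Let $u$ be a nilpotent endomorphism of a free $S$-module $L$ of finite rank, having the same Jordan type on $L\otimes k$ and on $L\otimes K$. Then every Jordan basis of $L\otimes k$ lifts to a Jordan basis of $L$.
\end{lemma}

\begin{proof}
The cokernel of $u^i$ has the same dimension over $k$ and over $K$, so it is free. Hence $\ker u^i$ is a direct summand of $L$ that reduces to the kernel of $u^i$ on $L\otimes k$. Lift the generator of each block of size $i$ to an element $m\in\ker u^i$. By Nakayama's lemma, the resulting elements $m,um,\ldots,u^{i-1}m$ form a basis of $L$.
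\end{proof}

For the rest of this section, $z$ is a nilpotent endomorphism of a vector space $M$. We put $R=\End_k(M)$ and consider the derivation
$$\delta:R\to R,\qquad X\mapsto [X,z]=Xz-zX.$$
Its kernel $Z$ is the centralizer of $z$. The spaces $\delta R$ and $\delta^2R$ are $Z$-bimodules, and
$$I:=Z\cap\delta R$$
is a two-sided ideal of $Z$.

\begin{defi}
An element $w\in Z$ is called \emph{admissible} if $z+tw$ is a nilpotent operator on $M\otimes k(t)$ with the same Jordan type as $z$.
\end{defi}

\begin{lemma}\label{tangent}
If $w$ is admissible, then $w\in I$, and $[A,w]\in I$ for every $A\in R$ with $\delta A=w$.
\end{lemma}

\begin{proof}
Lemma \ref{form}, applied to $S=k[[t]]$, provides $g=1+tA_1+t^2A_2+\cdots\in R[[t]]$ with $gz=(z+tw)g$. The coefficients of $t$ and $t^2$ give $\delta A_1=w$ and $\delta A_2=wA_1$. Therefore
$$[A_1,w]=\delta(A_1^2-2A_2)\qquad\text{and}\qquad \delta[A_1,w]=[w,w]=0,$$
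so that $[A_1,w]\in I$. Any other $A$ differs from $A_1$ by an element of $Z$, and $[Z,w]\subseteq I$.
\end{proof}

\begin{lemma}\label{products}
Let $p\geq 5$, and let $D\in R$ satisfy $\delta^2D=0$.
\begin{enumerate}[(i)]
\item We have $I^2\subseteq\delta^2R$.
\item A product of $D$ and two elements of $I$, in any order, lies in $\delta R$.
\item A product of $D$ and three elements of $I$, in any order, lies in $\delta^2R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $I=\delta(\ker\delta^2)$. Let $D_1,\ldots,D_m\in\ker\delta^2$. For $X\subseteq\{1,\ldots,m\}$, let $\Pi_X$ be the product of $m$ factors whose $i$-th factor is $D_i$ if $i\in X$ and $\delta D_i$ otherwise. Then $\delta\Pi_X=\sum_{i\in X}\Pi_{X\setminus\{i\}}$. For $m=2,3,4$, respectively, we obtain
\begin{align*}
2\Pi_\emptyset&=\delta^2\Pi_{12},\\
2\Pi_1&=\delta(\Pi_{12}+\Pi_{13}-\Pi_{23}),\\
6\Pi_1&=\delta^2(\Pi_{123}+\Pi_{124}+\Pi_{134}-2\Pi_{234}).
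\end{align*}
These identities remain valid when the subscripts are permuted, and the assertions follow.
\end{proof}

Next we use the grading given by an $\mathfrak{sl}_2$-triple through $z$. Fix a decomposition of $M$ into Jordan blocks. A block of size $d$ has a basis $m_i=z^im_0$, $0\leq i<d$, and we give $m_i$ the \emph{weight} $2i+1-d\in\mathbb{Z}$. Define $h,f\in R$ by
$$hm_i=(2i+1-d)m_i,\qquad fm_i=i(d-i)m_{i-1}.$$
Then
\begin{equation}\label{triple}
\delta h=2z,\qquad \delta f=-h.
\end{equation}
The weights induce a $\mathbb{Z}$-grading of $R$. We write $X_l$ for the component of weight $l$ of $X\in R$, so that $[h,X_l]=lX_l$. Since $z$ has weight $2$, the subspaces $Z$, $\delta R$, $\delta^2R$ and $I$ are graded.

\begin{lemma}\label{weights}
The algebra $Z$ has no components of negative weight. Let $e\in Z$ be the projection onto a block of size $d$, where $2\leq d\leq p-2$. Then $eX=Xe=0$ in each of the following cases:
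\begin{enumerate}[(i)]
\item $X\in I$ has weight $0$.
\item $X\in Z\cap\delta^2R$ has weight $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $z$-linear maps from a block of size $c$ to a block of size $c'$ have a basis given by $m_0\mapsto m'_i$ with $\max\{0,c'-c\}\leq i<c'$. Such a map has weight $2i+c-c'\geq|c-c'|$, which proves the first assertion.

As $\delta R$ and $\delta^2R$ are $Z$-bimodules, we may assume that $X$ maps one block to another and vanishes on the remaining ones, and that one of the two blocks has size $d$. We have to show $X=0$. The identity $\tr(\delta(Y)Y')=-\tr(Y\delta(Y'))$ shows that $\delta^iR$ is orthogonal to $\ker\delta^i$ under the trace form.

$(i)$: Here $X$ is a multiple of an isomorphism $\varphi$ between two blocks of size $d$. Its inverse $\psi$, extended by zero, lies in $Z$, and $\tr(\varphi\psi)=d\neq 0$. Hence $X=0$.

$(ii)$: The two blocks have sizes $c$ and $c+1$ with $1\leq c\leq p-2$, and $X$ is a multiple of one of the maps
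$$\varphi:m_i\mapsto m'_{i+1},\qquad \psi:m'_i\mapsto m_i\qquad(m_c:=0).$$
By \eqref{triple}, we have $\delta[f,\psi]=-[h,\psi]=-\psi$, so $[f,\psi]\in\ker\delta^2$. Likewise $[f,\varphi]\in\ker\delta^2$. Since $[f,\psi]m'_i=-im_{i-1}$ for $1\leq i\leq c$, we get
$$\tr(\psi[f,\varphi])=-\tr(\varphi[f,\psi])=\tfrac12c(c+1)\neq 0.$$
Thus neither $\varphi$ nor $\psi$ lies in $\delta^2R$, and $X=0$.
\end{proof}

\section{Groups with a Heisenberg subgroup}

In this section, we assume $p\geq 5$.

\subsection{The central element}
We keep the notation attached to $z$ in Section 1. The following statement is designed to cover groups and Lie algebras at the same time. For Lie algebras, one only needs the case $w=x+y$, $\rho=0$.

\begin{theorem}\label{central}
Let $x,y,w\in Z$ be admissible. Suppose that
$$w-x-y\in I^2\qquad\text{and}\qquad [x,y]=z(1+\rho)$$
for some nilpotent $\rho\in I$. Then $z$ has no Jordan block of size $d$ with $2\leq d\leq p-2$.
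\end{theorem}

\begin{proof}
By Lemma \ref{tangent}, we have $x,y,w\in I$, and hence $z=[x,y](1+\rho)^{-1}\in I^2$. Choose $A,B,D\in R$ with
$$\delta A=x,\qquad\delta B=y,\qquad\delta D=\rho.$$
These three elements lie in $\ker\delta^2$. We first show that
\begin{equation}\label{q}
q:=[A,y]-Dz-\tfrac12h\qquad\text{and}\qquad q':=[B,x]+Dz+\tfrac12h\qquad\text{belong to }I.
\end{equation}
Write $w=x+y+\sum_l(\delta A_l)b_l$ with $A_l\in\ker\delta^2$ and $b_l\in I$. The element $C=A+B+\sum_lA_lb_l$ satisfies $\delta C=w$, and
$$[C,w]-[A+B,x+y]=\sum_l[A+B,(\delta A_l)b_l]+\sum_l[A_lb_l,w]$$
lies in $\delta R$ by Lemma \ref{products}(ii). According to Lemma \ref{tangent}, so do $[C,w]$, $[A,x]$ and $[B,y]$. Consequently, $[A,y]+[B,x]\in\delta R$. We also have $[A,y]-[B,x]=\delta[A,B]$, so both $[A,y]$ and $[B,x]$ lie in $\delta R$. The same holds for $h$ by \eqref{triple}, and for $Dz$ by Lemma \ref{products}(ii). Finally,
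$$\delta q=[x,y]-\rho z-z=0,\qquad\delta q'=[y,x]+\rho z+z=0.$$
This proves \eqref{q}.

Now consider the Jacobi identity
$$[A,[x,y]]=[[A,x],y]+[x,[A,y]].$$
Its left-hand side equals $x+[A,z\rho]$. Substituting $[A,y]=q+Dz+\frac12h$, we arrive at
$$x+\tfrac12[h,x]=[[A,x],y]+[x,q]+[x,Dz]-[A,z\rho].$$
In the same way, the Jacobi identity for $[B,[x,y]]$ gives
$$y+\tfrac12[h,y]=[x,[B,y]]+[q',y]-[Dz,y]-[B,z\rho].$$
On each right-hand side, the first two terms lie in $I^2$. Since $z\in I^2$, the last two are sums of products as in Lemma \ref{products}(iii). Thus both sides lie in $\delta^2R$. Their components of weight $1$ are $\frac32x_1$ and $\frac32y_1$, and therefore
$$x_1,\,y_1\in Z\cap\delta^2R.$$

Suppose that $e$ is the projection onto a block of size $d$ with $2\leq d\leq p-2$. By Lemma \ref{weights}, the elements $x_0,y_0,\rho_0,x_1,y_1$ are annihilated by $e$ from both sides. Hence all components of $e[x,y]e$ have weight at least $4$. However, the component of weight $2$ of $ez(1+\rho)e$ is $ze$, which is non-zero because $d\geq 2$. This is a contradiction.
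\end{proof}

\subsection{Finite groups and Frobenius kernels}
Let $\He_p$ be the non-abelian group of order $p^3$ and exponent $p$. Let $\mathfrak{h}$ be the Lie algebra with basis $x,y,z$, where $z=[x,y]$ is central, endowed with the trivial $p$-map.

\begin{cor}\label{heis}
A module of constant Jordan type for $\He_p$, or for the restricted Lie algebra $\mathfrak{h}$, only has blocks of sizes $1$, $p-1$ and $p$.
\end{cor}

\begin{proof}
We use the same letter for an element and its action on the module. In the case of $\mathfrak{h}$, put $w=x+y$ and $\rho=0$. The group $\He_p$ has generators $g,g'$ such that $gg'=cg'g$, where $c$ generates the centre. Here we put
$$x=g-1,\quad y=g'-1,\quad z=c-1,\quad w=gg'-1,\quad\rho=g'g-1.$$
Then $w=x+y+xy$, the element $\rho=x+y+yx$ is nilpotent, and $[x,y]=z(1+\rho)$.

In both cases, $z$ is a $\pi$-point, and so are $z+tx$, $z+ty$ and $z+tw$ over $k(t)$. Indeed, each of the latter belongs to an elementary abelian subgroup of rank two, respectively to a two-dimensional abelian subalgebra with trivial $p$-map. Thus $x,y,w$ are admissible. Lemma \ref{tangent} gives $x,y\in I$, whence $\rho\in I$ and $w-x-y\in I^2$. Now apply Theorem \ref{central}.
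\end{proof}

\begin{rem}
Only four $\pi$-points enter the proof. The conclusion therefore holds for the Jordan type of $z$ on any module on which $z$ has maximal Jordan type in the sense of \cite{fps}.
\end{rem}

To pass to arbitrary finite groups, we record two standard group-theoretic facts.

\begin{lemma}\label{groups}
Let $P$ be a Sylow $p$-subgroup of a finite group $G$.
\begin{enumerate}[(i)]
\item If $P$ contains two non-commuting elements of order $p$, then it has a subgroup isomorphic to $\He_p$.
\item Otherwise, $E=\{g\in P\mid g^p=1\}$ is an elementary abelian subgroup. If $G$ is $p$-solvable and $O_{p'}(G)=1$, then $E$ is normal in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$: Let $U$ be maximal among the normal elementary abelian subgroups of $P$. As $p$ is odd, a theorem of Alperin \cite{alp} says that $U$ contains every element of order $p$ of $C_P(U)$. By assumption, some $g\in P$ of order $p$ lies outside $U$, and hence acts on $U$ as a non-trivial unipotent linear map. So there is $g'\in U$ whose commutator $c$ with $g$ is non-trivial and commutes with $g$. As $c\in U$, we obtain $\langle g,g'\rangle\cong\He_p$.

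$(ii)$: The first assertion is clear. Put $Q=O_p(G)$. Then $E\cap Q$ is characteristic in $Q$. The elements of $G$ that centralize both $E\cap Q$ and $Q/(E\cap Q)$ form a normal subgroup $L$, which contains $E$. The group $L/C_G(Q)$ stabilizes a normal series of $Q$ and thus is a $p$-group. Since $C_G(Q)\subseteq Q$ by \cite[1.2.3]{hh}, $L$ is a $p$-group as well. Hence $E\subseteq L\subseteq Q$, and $E=E\cap Q$ is normal.
\end{proof}

\begin{proof}[Proof of Theorem A]
In case (i), we restrict to the subgroup provided by Lemma \ref{groups}(i). In case (ii), we restrict to the subgroup scheme of height one with Lie algebra $\mathfrak{h}$. By Corollary \ref{heis}, every stable type has the form $a[1]+b[p-1]$. This type is realized by $k^{\oplus a}\oplus(\Omega_Gk)^{\oplus b}$.

Let $G$ be $p$-solvable of order divisible by $p$, and suppose that (i) fails. Elementary abelian $p$-subgroups of $G$ embed into $G/O_{p'}(G)$, so inflation from this quotient preserves constant Jordan types. We may thus assume $O_{p'}(G)=1$. By Lemma \ref{groups}(ii), there is a normal subgroup $E\cong E_r$, $r\geq1$, containing all elements of order $p$. Let $M$ be a $kE$-module of constant Jordan type. The restriction of $kG\otimes_{kE}M$ to $E$ is a direct sum of conjugates of $M$, so the induced module has constant Jordan type $[G:E]\cdot\Jt(M)$. For $1\leq d\leq p$, the module $M=kE/\rad^d(kE)$ has constant Jordan type with a block of size $d$ (cf. \cite[\S 1]{worch}).
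\end{proof}

{\bf Examples}
\begin{enumerate}
\item For $n\geq p^2$, the symmetric and alternating groups of degree $n$ contain $\mathbb{Z}_p\wr\mathbb{Z}_p$. This is a non-abelian $p$-group generated by elements of order $p$, so Theorem A applies.

\item Let $\mathbf{G}$ be a simple algebraic group of rank at least two, with highest root $\gamma$. Choose a root $\alpha$ with $\langle\alpha,\gamma^\vee\rangle=1$. Then $\beta=\gamma-\alpha$ is a root with the same property. Since $\gamma$ is the only root whose pairing with $\gamma^\vee$ exceeds $1$, it is the only root of the form $i\alpha+j\beta$ with $i,j\geq1$. The structure constant $N_{\alpha\beta}\in\{\pm1,\pm2,\pm3\}$ is non-zero in $k$. Hence the root vectors for $\alpha,\beta,\gamma$ span a copy of $\mathfrak{h}$ in $\Lie(\mathbf{G})$, and the root elements $x_\alpha(1),x_\beta(1)$ generate a copy of $\He_p$. Theorem A thus applies to all Frobenius kernels of $\mathbf{G}$ and to the Chevalley groups $\mathbf{G}(\mathbb{F}_{p^m})$.

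\item The condition on the rank is needed. The simple restricted $\mathfrak{sl}_2$-module of dimension $i\leq p$ has constant Jordan type $[i]$, so every Jordan type occurs over the first Frobenius kernel of $\mathrm{SL}_2$.
\end{enumerate}

\section{Frobenius descent for elementary abelian $p$-groups}

From now on, $p$ is arbitrary unless stated otherwise. Theorem B is empty for $r=1$, so we let $r\geq2$. Let $\PP$ be the projective space of lines in $V$, of dimension $n=r-1$. The Frobenius morphism $F:\PP\to\PP$ is the morphism over $k$ that raises the coordinates to their $p$-th powers. It is finite and faithfully flat.

\subsection{Connections on projective space}
A \emph{connection} on a coherent sheaf $\cG$ is a $k$-linear map $\nabla:\cG\to\cG\otimes\Omega^1_\PP$ satisfying the Leibniz rule. We do not require it to be flat. Its curvature is an $\cO$-linear map $\cG\to\cG\otimes\Omega^2_\PP$. If the curvature vanishes, then the $p$-curvature is an $\cO$-linear map $\cG\to\cG\otimes F^*\Omega^1_\PP$ with $\nabla$-stable kernel. In local coordinates $b_1,\ldots,b_n$, its components are the operators $\nabla_i^p$, where $\nabla_i=\nabla_{\partial/\partial b_i}$. By Cartier's theorem \cite[5.1]{katz}, a coherent sheaf with a connection of curvature and $p$-curvature zero has the form $F^*\cE$ with $\cE$ coherent. If $F^*\cE$ is locally free, then so is $\cE$.

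\begin{lemma}\label{finite}
If a coherent sheaf of finite support has a connection, then its length is divisible by $p^n$.
\end{lemma}

\begin{proof}
We may assume that the support is the point $b_1=\cdots=b_n=0$. The filtration by the powers of the ideal $(b_1^p,\ldots,b_n^p)$ is $\nabla$-stable. It therefore suffices to consider a vector space with commuting operators $b_i$ and further operators $\nabla_i$ such that $b_i^p=0$, $[\nabla_i,b_i]=1$, and $[\nabla_i,b_l]=0$ for $i\neq l$. For $s\in\ker b_1$, we have
$$b_1^{p-1}\nabla_1^{p-1}s=(-1)^{p-1}(p-1)!\,s.$$
Hence all Jordan blocks of $b_1$ have size $p$, and the dimension of our space is $p\cdot\dim_k\ker b_1$. As $\ker b_1$ is stable under $b_i$ and $\nabla_i$ for $i\geq2$, induction on $n$ finishes the proof.
\end{proof}

\begin{lemma}\label{sub}
Let $\cG\neq0$ be a coherent sheaf with a connection, and suppose that $\cG$ has no non-zero subsheaf of finite support. Then $\cG$ has a non-zero $\nabla$-stable subsheaf of the form $F^*\cE$.
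\end{lemma}

\begin{proof}
The hypothesis implies $H^0(\cG(i))=0$ for $i\ll0$. Let $m$ be minimal with $H^0(\cG(m))\neq0$, and let $\cG_0$ be the image of a non-zero map $\cO(-m)\to\cG$.

Call a coherent sheaf $\cH$ \emph{negative} if $H^0(\cH(i))=0$ for all $i\leq m$. There is no non-zero map from $\cG_0$ to a negative sheaf. Since $\Omega^1_\PP$ is a subbundle of $\cO(-1)^{\oplus r}$, the class of negative sheaves is closed under tensoring with $\Omega^1_\PP$. It is also closed under subsheaves and extensions. It contains $\cG\otimes\Omega^2_\PP$ and $\cG\otimes F^*\Omega^1_\PP$, which embed into direct sums of copies of $\cG(-2)$ and $\cG(-p)$, respectively.

Let $\cK_0\subseteq\cG$ be the kernel of the curvature, and let $\cK_{i+1}$ be the kernel of the $\cO$-linear map
$$\cK_i\to(\cG/\cK_i)\otimes\Omega^1_\PP$$
induced by $\nabla$. By induction, each $\cG/\cK_i$ is negative. So $\cG_0$ lies in $\bigcap_i\cK_i$, which is $\nabla$-stable. Let $\cG'$ be the smallest $\nabla$-stable submodule containing $\cG_0$. It is the union of an ascending chain of coherent subsheaves and hence coherent. Its connection is flat, since $\cG'\subseteq\cK_0$. The $p$-curvature of $\cG'$ takes values in a negative sheaf, so its kernel contains $\cG_0$. By Cartier's theorem, this kernel is the required subsheaf.
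\end{proof}

We write $K_0(\PP)$ for the Grothendieck group of coherent sheaves and $[\mathrm{pt}]$ for the class of a point.

\begin{prop}\label{class}~
\begin{enumerate}[(i)]
\item For $N\in\mathbb{Z}$, we have $N[\mathrm{pt}]\in F^*K_0(\PP)$ if and only if $p^n$ divides $N$.
\item If a coherent sheaf $\cG$ has a connection, then $[\cG]\in F^*K_0(\PP)$.
\end{enumerate}
\end{prop}

\begin{proof}
$(i)$: We have $K_0(\PP)=\mathbb{Z}[\eta]/(\eta^{n+1})$, where $\eta=1-[\cO(-1)]$ and $\eta^n=[\mathrm{pt}]$. Since $F^*\eta=1-(1-\eta)^p$, we get $F^*\eta^i\equiv p^i\eta^i$ modulo $\eta^{i+1}$. Thus only multiples of $\eta^n$ are mapped to multiples of $\eta^n$, and $F^*\eta^n=p^n\eta^n$.

$(ii)$: By the Leibniz rule, the largest subsheaf of $\cG$ with finite support is $\nabla$-stable. If $\cG\neq0$, then (i) and the two preceding lemmas provide a non-zero $\nabla$-stable subsheaf whose class lies in $F^*K_0(\PP)$. The quotient inherits a connection, and we repeat the argument. The process ends because $\cG$ is noetherian.
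\end{proof}

\subsection{Missing block sizes}
Let $M$ be a $kE_r$-module of constant Jordan type $\sum_ia_i[i]$, and put $\cM=M\otimes_k\cO$. On the $l$-th standard chart of $\PP$, the line bundle $\cO(-1)\subseteq V\otimes\cO$ is generated by
$$u=x_l+\sum_{i\neq l}b_ix_i,$$
which acts on $\cM$. The subsheaves $\ker u^c$ and $u^c\cM$ do not depend on the chosen generator. They are therefore defined on all of $\PP$, and they are stable under $V$. By Lemma \ref{form}, the operator $u$ has a Jordan basis over the local ring of every closed point.

A local vector field $\partial$ acts on $\cM$ and on $V\otimes\cO$ through the second factor. The operator $[\partial,u]=\partial(u)$ is a section of $V\otimes\cO$ and hence commutes with $u$. This gives $[\partial,u^{c+1}]=(c+1)\partial(u)u^c$, and consequently
\begin{equation}\label{shift}
\partial(\ker u^c)\subseteq\ker u^{c+1},\qquad\partial(u^{c+1}\cM)\subseteq u^c\cM\qquad(c\geq0).
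\end{equation}

Let $\cC=\bigwedge^\bullet V\otimes_k\cM$ be the Koszul complex of the action of $V$, with differential
$$d(v_1\wedge\cdots\wedge v_i\otimes m)=\sum_l(-1)^{l-1}v_1\wedge\cdots\wedge\widehat{v_l}\wedge\cdots\wedge v_i\otimes v_lm.$$
The map $d$ is $\cO$-linear and commutes with every $\partial$. For $1\leq j<p$, we define
\begin{align*}
\cA&=u\wedge\cC+\textstyle\bigwedge^\bullet V\otimes(u\cM+\ker u^j),\\
\cB&=u\wedge u\cC+\textstyle\bigwedge^\bullet V\otimes(u^2\cM+\ker u^{j-1}),
\end{align*}
where $u\cC=\bigwedge^\bullet V\otimes u\cM$. In view of $d(u\wedge\gamma)=u\gamma-u\wedge d\gamma$, these are subcomplexes $\cB\subseteq\cA\subseteq\cC$.

\begin{prop}\label{koszul}
If $a_j=0$, then every homology sheaf of $\cC/\cA$ has a connection.
\end{prop}

\begin{proof}
We claim that $\cA/\cB$ is acyclic. On the $l$-th chart, we have $V\otimes\cO=\cO u\oplus(V'\otimes\cO)$, where $V'$ is spanned by the $x_i$ with $i\neq l$. Decompose $\cA$ and $\cB$ accordingly. This identifies $\cA/\cB$ with the cone of the map of Koszul complexes for $V'$ induced by
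$$u:\ \frac{\cM}{u\cM+\ker u^{j-1}}\longrightarrow\frac{u\cM+\ker u^j}{u^2\cM+\ker u^{j-1}}.$$
We check on a local Jordan basis that this $V'$-linear map is bijective. A block of size less than $j$ contributes zero to both sides. For a block $J$ of size greater than $j$, we have $J\cap\ker u^{j-1}\subseteq u^2J$ and $J\cap\ker u^j\subseteq uJ$, so it contributes the isomorphism $J/uJ\to uJ/u^2J$. As there are no blocks of size $j$, the claim follows.

Hence the projection $\pi:\cC/\cB\to\cC/\cA$ is a quasi-isomorphism. By \eqref{shift} and the formula $\partial(u\wedge u\gamma)=\partial(u)\wedge u\gamma+u\wedge\partial(u\gamma)$, we have $\partial\cB\subseteq\cA$. Differentiation thus induces a $k$-linear chain map
$$D:\cC/\cB\to(\cC/\cA)\otimes\Omega^1_\PP$$
such that $D(a\gamma)=aD(\gamma)+\pi(\gamma)\otimes\mathrm{d}a$ for local functions $a$. Since $\Omega^1_\PP$ is locally free, $H_i(D)\circ H_i(\pi)^{-1}$ is a connection on $H_i(\cC/\cA)$.
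\end{proof}

\begin{proof}[Proof of Theorem B]
Put $N=a_{j+1}+\cdots+a_p$ and $\cQ=(V\otimes\cO)/\cO(-1)$. The terms of $\cC/\cA$ are $\bigwedge^i\cQ\otimes\cN$, where $\cN=\cM/(u\cM+\ker u^j)$ is locally free of rank $N$.

A non-zero element of $V$ defines a section of the rank $n$ bundle $\cQ$ whose zero scheme is one reduced point. The Koszul resolution of this point has terms $\bigwedge^i\cQ^*\cong(\bigwedge^{n-i}\cQ)(-1)$, whence $\sum_i(-1)^i[\bigwedge^i\cQ]=(-1)^n[\mathrm{pt}]$. It follows that
$$\sum_i(-1)^i[H_i(\cC/\cA)]=(-1)^n[\mathrm{pt}]\cdot[\cN]=(-1)^nN[\mathrm{pt}].$$
By Propositions \ref{koszul} and \ref{class}(ii), the left-hand side lies in $F^*K_0(\PP)$. Proposition \ref{class}(i) now shows that $p^n=p^{r-1}$ divides $N$.
\end{proof}

\begin{cor}~
\begin{enumerate}[(i)]
\item Suppose that a stable type $\sum_{i<p}a_i[i]$ with $a_j=0$ for some $1\leq j<p$ occurs over $E_r$. For all sufficiently large $c$, the type $\sum_{i<p}a_i[i]+c[p]$ occurs if and only if $p^{r-1}$ divides $c+\sum_{j<i<p}a_i$.
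\item Let $p\geq5$, and let $G$ be a finite group of $p$-rank $r$ as in Theorem A(i). Then every constant Jordan type over $G$ has the form $a[1]+b[p-1]+c[p]$, where $p^{r-1}$ divides $b+c$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), necessity is Theorem B, and sufficiency follows by adding free modules. For (ii), combine Theorem A with the case $j=2$ of Theorem B.
\end{proof}

\subsection{The bundle $\cF_1(M)$}
For $c,l\geq1$, we put
$$\cH_{c,l}=\ker u^c/(\ker u^c\cap u^l\cM).$$
The bundle of Benson and Pevtsova is $\cF_1(M)=\cH_{1,1}$, and it has rank $a_1$ \cite[\S 2]{bp}.

\begin{prop}\label{conn}
If $a_2=0$, then $\cF_1(M)$ has a connection that is natural in $M$ and compatible with restriction to linear subspaces of $\PP$. If $a_2=a_3=0$, then this connection is flat.
\end{prop}

\begin{proof}
There are canonical maps $\cH_{c,l+1}\to\cH_{c,l}\to\cH_{c+1,l}$. A block of size at least $c+l$ contributes zero to $\cH_{c,l}$. So if $a_i=0$ for $2\leq i<c+l$, then the canonical maps identify $\cH_{c,l}$ with $\cF_1(M)$.

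By \eqref{shift}, a vector field $\partial$ induces maps $\cH_{c,l+1}\to\cH_{c+1,l}$, and these commute with the canonical maps. For $a_2=0$, we define $\nabla_\partial$ to be the induced map $\cH_{1,2}\to\cH_{2,1}$. The Leibniz rule and naturality are clear. The existence of local Jordan bases shows that the construction commutes with restriction to subspaces of $V$ (cf. \cite[\S 3]{bc}).

If also $a_3=0$, then $\nabla_\partial\nabla_{\partial'}$ is the map $\cH_{1,3}\to\cH_{3,1}$ induced by $\partial\partial'$. Since coordinate vector fields commute, the connection is flat.
\end{proof}

The map $F^*$ multiplies cycle classes of codimension $i$ by $p^i$. Proposition \ref{class}(ii) therefore yields the following strengthening of \cite[1.2]{bp}.

\begin{cor}
If $a_2=0$, then $p^i$ divides the Chern number $c_i(\cF_1(M))$ for $1\leq i\leq r-1$.
\end{cor}

By Theorem A, this applies to the restrictions of all modules of constant Jordan type over the finite groups listed there. It remains to compute the $p$-curvature.

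\begin{proof}[Proof of Theorem C]
Every Frobenius pullback of a vector bundle is realized by \cite[1.1]{bp}. Conversely, let $M$ have stable type $s[1]$. As $p\geq5$, Proposition \ref{conn} provides a flat connection on $\cF_1(M)$. In view of Cartier's theorem, we have to show that the $\cO$-linear operators $\nabla_i^p$ vanish. The value of $\nabla_i^p$ at a point can be computed on the line through that point in the direction of $b_i$. We may thus assume $r=2$, and we write $E=E_2$.

A homomorphism $\varphi:\Omega_E^{2m}k\to M$ induces a map $\cF_1(\varphi)$ that is compatible with the connections. Its source is a line bundle, whose $p$-curvature is a global section of $F^*\Omega^1_\PP\cong\cO(-2p)$ and hence zero. So the $p$-curvature of $\cF_1(M)$ vanishes on the image of every $\cF_1(\varphi)$. It suffices to show that these images span the fibre at one point, for then they generate the bundle on a dense open set.

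From now on, $u$ denotes a non-zero element of $V$, and $k[u]\cong k[T]/(T^p)$ is the subalgebra it generates. The fibre of $\cF_1(M)$ at the corresponding point is
$$\ker u/u^{p-1}M=\Ext^{2m}_{k[u]}(k,M)\qquad(m\geq1).$$
Over $k[u]$, the module $\Omega_E^{2m}k$ is the sum of $k$ and a free module. Hence the image of $\cF_1(\varphi)$ in this fibre is spanned by the restriction of the cohomology class of $\varphi$. We are reduced to finding $u$ and $m$ for which
\begin{equation}\label{res}
\mathrm{res}:\Ext^{2m}_{kE}(k,M)\to\Ext^{2m}_{k[u]}(k,M)
\end{equation}
is surjective. For this, we use a general cohomology operator, as in \cite[\S 3]{eis}.

Grade $kE$ by $\deg x_i=1$. The classes of internal degree $p$ in $\Ext^2_{kE}(k,k)$ form a plane with basis $\xi_1,\xi_2$, and $\Ext^*_{kE}(k,M)$ is a finitely generated graded module over the polynomial ring $k[\xi_1,\xi_2]$. Let $\chi_u$ be the inflation of a generator of $\Ext^2_{kE/(u)}(k,k)$. It lies in this plane, and it restricts to zero on $k[u']$, $0\neq u'\in V$, exactly when $u'\in ku$. Distinct points of $\PP$ thus give non-proportional classes. We can therefore choose $u$ so that $\chi_u$ lies in no associated prime of $\Ext^*_{kE}(k,M)$ other than $(\xi_1,\xi_2)$. Then multiplication by $\chi_u$ is injective in all large degrees.

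Extend $u$ to a basis $u,v$ of $V$, so that $kE=k[u]\otimes k[v]$. The tensor product of the two periodic resolutions of $k$ shows that $\Ext^*_{kE}(k,M)$ is the cohomology of a double complex $C$ with $C^{a,b}=M$ for $a,b\geq0$. Its horizontal maps are $u,u^{p-1},u,\ldots$, and its vertical maps are $\pm v,\pm v^{p-1},\pm v,\ldots$. The rows $b\geq2$ form a subcomplex isomorphic to a shift of $C$, and its inclusion induces multiplication by $\chi_u$, up to a non-zero scalar. Let $C'$ be the quotient, which consists of the rows $b=0,1$. We obtain exact sequences
\begin{gather*}
H^{2m}(C)\to H^{2m}(C')\to H^{2m-1}(C)\xrightarrow{\ \chi_u\ }H^{2m+1}(C),\\
H^{2m}(C')\to\ker u/u^{p-1}M\xrightarrow{\ v\ }\ker u/u^{p-1}M,
\end{gather*}
and \eqref{res} is the composite of the two leftmost maps. The first of them is surjective for large $m$ by the choice of $u$. Lemma \ref{tangent}, applied with $z=u$, gives $v=[A,u]$ for some $A\in\End_k(M)$. Hence
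$$v(\ker u)\subseteq\ker u\cap uM=u^{p-1}M,$$
and the second map is surjective as well.
\end{proof}

\begin{rem}
For $p=3$, the projective blocks have size $3$, and the proof of flatness does not apply. We leave Theorem C open in this case. We also do not know whether the last assertion of Theorem A holds without $p$-solvability.
\end{rem}

\end{document}
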